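\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{invariant}[theorem]{Invariant}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\lev}{lev}

\title{$(1+\eps)$-Approximate Minimum $T$-Joins and\\ Metric Perfect Matchings in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
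We give a Las Vegas algorithm that computes a $(1+\eps)$-approximate minimum-weight $T$-join in a graph with $n$ vertices, $m$ edges and nonnegative weights in expected time $2^{O(1/\eps)}\, m \poly(\log n)$. To our knowledge, the best ratio previously available in near-linear time was $2+o(1)$, by the method of Goemans and Williamson, while ratio $1+\eps$ took $\tO(\min\{m^{1.5},mn+n^{2.5}\})$ time. For every fixed $\eps$, we obtain a $(1+\eps)$-approximate minimum-cost perfect matching in any $n$-point metric in $\tO(n^2)$ time, improving on $\tO(n^{2.5})$. We also obtain a $(3/2+\eps)$-approximate traveling salesman tour in the shortest-path metric of a weighted graph in $\tO(m)$ time, improving on the $\tO(m+n^{1.5})$ bound of Chekuri and Quanrud.

The algorithm is built on the bounded-size search structures that Fischer, Mitrovi\'c and Uitto introduced for streaming maximum matching. We run these structures on a graph of residual distances that is never written down.
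\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with nonnegative edge weights, and let $T\subseteq V$ be a set of \emph{terminals}. A \emph{$T$-join} is an edge set whose odd-degree vertices are exactly the terminals. Finding a lightest $T$-join is a classical problem of combinatorial optimization~\cite{EJ73}. It is equivalent to finding a minimum-cost perfect matching of $T$ in the shortest-path metric. It solves the Chinese postman problem, and it is the expensive step of the Christofides--Serdyukov algorithm for the metric traveling salesman problem (TSP)~\cite{Chr76,Ser78}.

Scaling algorithms for weighted matching~\cite{GT91,DPS18} give a $(1+\eps)$-approximate $T$-join in time $\tO(\min\{m^{1.5},mn+n^{2.5}\})$.\footnote{The notation $\tO$ suppresses factors polylogarithmic in $n$. In the introduction, $\eps$ is fixed unless it appears in a bound.} For an explicitly given metric they take $\tO(n^{2.5})$ time. The primal-dual method of Goemans and Williamson~\cite{GW95} has near-linear implementations~\cite{CHLP01,GP02}, but it loses a factor of $2$.

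Two neighboring problems do have near-linear approximation schemes. The first is \emph{maximum}-weight matching, by the work of Duan and Pettie~\cite{DP14}. Their guarantee does not carry over, because an $\eps$-fraction of the terminals may account for almost the whole cost of a minimum perfect matching. The second is the \emph{bipartite} version of our problem, known as transshipment~\cite{She17,Li20,ASZ20}. Those algorithms use the linearity of flow conservation, which a $T$-join replaces with parity constraints. This leaves the following question.

\begin{framed}
\noindent\emph{Can a minimum $T$-join, or even a minimum-cost perfect matching in an explicitly given metric, be approximated within $1+\eps$ in time near-linear in the input size?}
\end{framed}

\subsection{Our Results}

\begin{table}[h]
\centering
\begin{tabular}{|l||l|l|}
\hline
Problem & This work & Earlier work\\ \hline
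$T$-join, ratio $1+\eps$ & $\tO(m)$ & $\tO(\min\{m^{1.5},mn+n^{2.5}\})$ \cite{GT91}\\ \hline
Metric perfect matching, ratio $1+\eps$ & $\tO(n^2)$ & $\tO(n^{2.5})$ \cite{GT91}\\ \hline
Metric TSP, ratio $3/2+\eps$ & $\tO(m)$ & $\tO(m+n^{1.5})$ \cite{CQ18}\\ \hline
\end{tabular}
\caption{Running times for fixed $\eps$, next to the best earlier bounds known to us.}
\end{table}

We answer the question affirmatively. Arithmetic operations on weights are assumed to take unit time.

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple graph with $n$ vertices, $m$ edges and nonnegative weights. Let $T\subseteq V$ have even size, and let $\eps\in(0,1]$. There is a randomized algorithm that always returns a $T$-join of weight at most $1+\eps$ times the minimum. Its expected running time is $2^{O(1/\eps)}\,m\log^{11}n$.
\end{theorem}

Taking $\eps=1/\log\log n$ gives ratio $1+o(1)$ in $\tO(m)$ time. We have not optimized the constants, and we leave open whether the dependence on $1/\eps$ can be made polynomial.

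\begin{corollary}\label{cor:main}
For fixed $\eps>0$, one can compute
\begin{enumerate}
\item a $(1+\eps)$-approximate minimum-cost perfect matching in a metric on an even number $n$ of points, in expected time $\tO(n^2)$;
\item a $(3/2+\eps)$-approximate TSP tour in the shortest-path metric of a connected weighted graph, in expected time $\tO(m)$;
\item a $(1+\eps)$-approximate Chinese postman tour, in expected time $\tO(m)$.
\end{enumerate}
\end{corollary}

\subsection{Other Related Work}

For points in the Euclidean plane, a near-linear approximation scheme was given by Varadarajan and Agarwal~\cite{VA99}. Chen~\cite{Che26} gives recent streaming and dynamic algorithms for approximate maximum-weight matching in general graphs. A recent preprint~\cite{OAI26} finds a maximum-cardinality matching in general graphs in $(n+m)^{1+o(1)}$ time. Its stated results are unweighted, and we do not use them. For fixed $\eps$, the overhead in Theorem~\ref{thm:main} is polylogarithmic rather than $n^{o(1)}$.

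Several of our tools are classical. The characterization of optimal joins by the absence of negative cycles is due to Guan~\cite{Gua62}. The relation between matching duals and distances in undirected graphs with negative edges was developed by Seb\H{o}~\cite{Seb90} and by Gabow and Sankowski~\cite{GS21}. Relaxed complementary slackness is used as in~\cite{GT91,DP14}. We choose scales by a shifting argument in the spirit of~\cite{HM85}, and our use of edges between Voronoi cells follows Mehlhorn~\cite{Meh88}.

\subsection{Roadmap}

Section~\ref{sec:prelim} fixes terminology, and Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:correct} proves its invariants. Section~\ref{sec:analysis} bounds the approximation ratio and the running time. Section~\ref{sec:access} implements the two operations through which the algorithm reads the graph. Section~\ref{sec:lift} shows how the final $T$-join is assembled.

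\subsection{Informal Outline and Challenges}

We process distance scales from small to large, in \emph{epochs}. An epoch matches some of the remaining terminals and assigns a price to each matched pair. Such decisions must be revocable. We therefore add an edge between the two terminals whose weight is minus their price. A later path may use this edge to undo the decision and collect a refund. We maintain that the resulting \emph{residual graph} has no negative cycle. In the end, this shows that the prices sum to at most the optimum.

At scale $\theta$, every path in the residual graph has weight at least $-\theta$. If $f$ terminals remain, the epoch is allowed an additive error of $O(\theta f)$. It increases $\theta$ by a factor of $2^{\Theta(1/\eps)}$. Within that range it picks the next scale so that all errors add up to an $\eps$-fraction of the optimum.

\paragraph{The first challenge.}
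A refund can be collected only once, so the paths chosen in an epoch compete for the negative edges. Resolving this competition looks like a flow problem with long paths. We simply ignore it during the epoch. When two paths meet, parity allows us to reconnect their ends. We show that any $k$ paths can be merged into a join by discarding $O(k)$ subpaths, and discarding a subpath costs at most $\theta$.

\paragraph{The second challenge.}
An epoch must now solve a non-bipartite matching problem on $f$ terminals under residual distances. We cannot afford to compute these $f^2$ distances. What we can compute quickly is a \emph{maximal} matching among nearly tight pairs. Even this takes some work, since a shortest-path computation from many sources may assign every target to the same source.

Here we use the key idea of Fischer, Mitrovi\'c and Uitto~\cite{FMU22}. Every free vertex grows its own search structure in depth-first order. Structures overtake parts of each other according to distance labels. Large structures are put on hold, which keeps all of them small enough to be discarded after an augmentation. The whole search advances by maximal matchings, and the number of steps depends only on the precision.

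\paragraph{A comparison with the algorithm of Fischer, Mitrovi\'c and Uitto.}
Labels, overtaking, holding and discarding all come from~\cite{FMU22}. We represent structures as alternating trees of blossoms, following Mitrovi\'c, Mukherjee, Sankowski and Sheu~\cite{MMSS25}. We process one label at a time through a restricted oracle, as do Mitrovi\'c and Sheu~\cite{MS25}. Huang and Su~\cite{HS23} used the search of~\cite{FMU22} inside a weighted primal-dual algorithm. These works treat maximization problems. Our oracle has a gap between the pairs it must cover and the pairs it may return, so we give a full analysis of the version we need. The new parts are the reduction from $T$-joins to a sequence of such searches and the implementation of the oracle.

\section{Definitions, Notations, and Preliminaries}\label{sec:prelim}

We write $w$ for the input weights and $\OPT$ for the minimum weight of a $T$-join. For an edge set $X$, let $\partial X$ be its set of odd-degree vertices. Paths and cycles are simple. A single vertex is a path of weight $0$, and two parallel edges form a cycle. Functions are extended to sets by summation. For a matching $N$, let $V(N)$ be the set of vertices it covers, and let $N[B]$ be the set of its edges inside $B$. A vertex outside $V(N)$ is \emph{free}.

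\begin{definition}[Residual Graph]
A \emph{residual graph} is obtained from $G$ by adding a matching of \emph{refund edges} between terminals. Each refund edge $e$ has a real \emph{price} $p(e)$. The weight of an edge is $\sigma(e)=w(e)$ if $e\in E$, and $\sigma(e)=-p(e)$ if $e$ is a refund edge. A terminal is \emph{open} if no refund edge covers it. We write $d(a,b)$ for the minimum weight of an $a$--$b$ path.
\end{definition}

\begin{invariant}[Scale $\theta$]\label{inv:scale}
Every cycle of the residual graph has weight at least $0$, and every path has weight at least $-\theta$.
\end{invariant}

\begin{observation}\label{obs:basic}
Under Invariant~\ref{inv:scale}:
\begin{enumerate}
\item[(i)] $d(a,c)\le d(a,b)+d(b,c)+2\theta$ for all vertices $a,b,c$.
\item[(ii)] Every edge set $X$ contains $|\partial X|/2$ paths that pair up $\partial X$ and have total weight at most $\sigma(X)$. They can be found in linear time.
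\end{enumerate}
\end{observation}
\begin{proof}
For (i), follow a shortest $a$--$b$ path until it first meets a shortest $b$--$c$ path, and continue on the latter to $c$. This discards two paths, each of weight at least $-\theta$. For (ii), decompose $X$ into cycles and $|\partial X|/2$ paths, and discard the cycles.
\end{proof}

\begin{definition}[Blossom]
Fix a matching $M$. A single vertex is a trivial \emph{blossom} and is its own \emph{base}. Let $B_0,\dots,B_{2k}$ be disjoint blossoms, with $k\ge1$. Suppose that edges $e_j$ join $B_j$ to $B_{j+1}$ cyclically, and that $e_j\in M$ exactly when $j$ is odd. Then the union of the $B_j$ is a blossom with \emph{children} $B_j$ and \emph{cycle edges} $e_j$. Its base is the base of $B_0$.
\end{definition}

We use the following standard facts~\cite{Edm65,Gab18}. A blossom $B$ has odd size, and $M$ is \emph{full} on it, meaning that $|M[B]|=\lfloor |B|/2\rfloor$. Every $a\in B$ has an even alternating \emph{canonical path} to the base. If $a\in B_0$, this is its canonical path in $B_0$. If $a\in B_j$ with $j\ne0$, the path goes to the base of $B_j$, leaves by the matched cycle edge, and follows the cycle to the base of $B_0$. It crosses each child by a canonical path or the reverse of one. Flipping a canonical path of a blossom whose base is free keeps the matching full on all sub-blossoms. Finally, an augmenting path in the graph with maximal blossoms contracted extends, by canonical paths, to an augmenting path in the original graph. After this augmentation all blossoms remain blossoms, possibly with new bases.

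\begin{definition}[Dual and Prices]\label{def:dual}
A \emph{dual} for $M$ consists of a laminar family $\Omega$ of blossoms closed under taking children, a real number $y(a)$ for each vertex, and a number $z_B\ge0$ for each nontrivial $B\in\Omega$. All trivial blossoms belong to $\Omega$. The \emph{price} of a pair of distinct vertices is
\[
p(a,b)=y(a)+y(b)-\sum_{B\ni a,b}z_B .
\]
\end{definition}

For every set $N$ of disjoint pairs we have
\begin{equation}\label{eq:price}
p(N)=y(V(N))-\sum_B z_B\,|N[B]|\ \ge\ y(V(N))-\sum_B z_B\lfloor |B|/2\rfloor .
\end{equation}

\section{Our Algorithm}\label{sec:alg}

\paragraph{Initialization and outline.}
Set $K=\lceil1500/\eps\rceil$ and $W=4^K$. Compute a minimum spanning tree and the unique $T$-join inside it. If this join has weight $0$, return it. Otherwise, let $L$ be the weight of its heaviest edge. The fundamental cut of that edge has an odd number of terminals on each side, and all its edges weigh at least $L$. Hence $L\le\OPT\le nL$. We cap all weights at $3nL$. This does not change $\OPT$, and no join of weight at most $2\,\OPT$ uses a capped edge.

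\begin{framed}
\noindent\textbf{Algorithm 1: the main loop.}
\begin{enumerate}
\item Set $G_0=G$, $U_0=T$ and $\theta_0=\eps L/(200n)$.
\item For $i=0,1,\dots$, while $U_i\neq\emptyset$:
 \begin{enumerate}
 \item Run \textsc{Epoch} on $(G_i,U_i,\theta_i)$. It returns an integer $\tau$ and a matching $M_i$ on $U_i$ with a dual.
 \item Obtain $G_{i+1}$ by adding each pair of $M_i$ as a refund edge, priced by this dual.
 \item Set $U_{i+1}=U_i\setminus V(M_i)$ and $\theta_{i+1}=2\tau\theta_i$.
 \end{enumerate}
\item Let $q$ be the number of epochs and set $X_q=\emptyset$. For $i=q-1,\dots,0$, obtain $X_i$ from $X_{i+1}$ by Lemma~\ref{lem:lift}. Return $X_0$.
\end{enumerate}
\end{framed}

We will show that $G_i$ satisfies Invariant~\ref{inv:scale} with $\theta=\theta_i$. The last step uses the following lemma, proved in Section~\ref{sec:lift}.

\begin{lemma}[Lifting]\label{lem:lift}
Given an edge set $X$ of $G_{i+1}$ with $\partial X\subseteq U_{i+1}$, one can compute an edge set $X'$ of $G_i$ with
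\[
\partial X'=\partial X\cup V(M_i)\qquad\text{and}\qquad \sigma(X')\le\sigma(X)+p(M_i)+45\,\theta_i|U_i| .
\]
The time needed is at most proportional to the time spent on epoch $i$, plus $O(m\log n)$.
\end{lemma}

\paragraph{Conventions within an epoch.}
Whenever we discuss a single epoch, we measure weights in units of $\theta_i$, so that $\theta=1$. We write $U=U_i$ and $f=|U|$, and $d$ denotes distance in $G_i$. The epoch maintains a matching $M$ and a dual $(y,z,\Omega)$ on the vertex set $U$.

\begin{invariant}[Feasibility]\label{inv:feas}
For all distinct $u,v\in U$, we have $p(u,v)<d(u,v)$. Every $z_B$ is a nonnegative even integer.
\end{invariant}

An epoch consists of \emph{phases}, during which $y$ and $z$ are fixed. The maximal blossoms at the start of a phase are its \emph{atoms}. Every nontrivial atom will have $z_B>0$. If $u$ and $v$ lie in different atoms, then $p(u,v)=y(u)+y(v)$.

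\subsection{Reading the Residual Graph (\textsc{Probe} and \textsc{Match})}

An epoch reads $G_i$ through two operations. Both are implemented in Section~\ref{sec:access}.

\begin{lemma}[\textsc{Probe}]\label{lem:probe}
With $O(Wm\log n)$ time for maintenance per epoch, the following operation takes $O(m\log^2n)$ time. The input is a nonempty set $S\subseteq V$ of sources with real offsets $a_s$. For every $x\in V$, the output contains a source $s(x)$ minimizing $a_s+d(s,x)$, the minimum value, and a shortest $s(x)$--$x$ path.

The paths are stored implicitly.  Each can be read starting from $x$, in $O(\log n)$ time per vertex. For every vertex, the returned paths through it have at most two distinct sources.
\end{lemma}

\begin{definition}[Tight Pairs and Links]
Let $u,v\in U$ lie in different atoms. The pair is \emph{tight} if $d(u,v)\le y(u)+y(v)+2$. A \emph{link} $e$ is such a pair $u,v$, tight or not, together with a \emph{route}. A route is a $u$--$v$ walk made of at most seven \emph{pieces}, each a single edge or a path returned by a probe. Let $\rho(e)$ be the total weight of the pieces. The link is \emph{admissible} if $\rho(e)\le y(u)+y(v)+18$.
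\end{definition}

All edges of $M$ and all cycle edges of $\Omega$ will be links that were admissible when they were found.

\begin{lemma}[\textsc{Match}]\label{lem:match}
Assume Invariants~\ref{inv:scale} and~\ref{inv:feas}. Let $\cA$ and $\cB$ be families of \emph{groups}, where each group is a union of atoms and all groups are disjoint. In expected time $O(m\log^9n)$, one can find admissible links from $\cA$ to $\cB$ that use each group at most once, such that no tight pair joins an unused group of $\cA$ to an unused group of $\cB$.
\end{lemma}

\subsection{A Single Epoch (\textsc{Epoch})}

\begin{framed}
\noindent\textbf{Algorithm 2: \textsc{Epoch}.}
\begin{enumerate}
\item Start with $M=\emptyset$, $y\equiv-1$ and no nontrivial blossoms.
\item Until \textsc{Adjust} has been executed $W$ times, repeat:
 \begin{enumerate}
 \item Run a phase.
 \item If the phase removed at most $f/W$ atoms, run \textsc{Adjust}.
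 \item While some maximal nontrivial blossom has $z_B=0$, delete it from $\Omega$.
 \end{enumerate}
\item Let $\phi_t$ be the number of free vertices of $U$ at the $t$-th \textsc{Adjust}. Choose $\tau\in\{2^{K+1},2^{K+2},\dots,2^{2K}\}$ minimizing $\tau\phi_\tau$. Return $\tau$, together with the matching and dual from the end of the iteration containing the $\tau$-th \textsc{Adjust}.
\end{enumerate}
\end{framed}

\subsection{A Single Phase}

A phase creates new blossoms with $z_B=0$. It also marks some atoms as \emph{removed} until the next phase. A \emph{node} is a current maximal blossom that is not removed.

Every node containing a free vertex is the root of a \emph{structure}, which is an alternating tree of nodes. Structures are disjoint, and each starts as its root alone. Nodes at even depth are \emph{outer} and nodes at odd depth are \emph{inner}. An inner node has exactly one child, its mate under $M$. Nodes outside all structures are \emph{unvisited} and come in matched pairs.

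Every matched edge between nodes has a \emph{label}, initially $W$. The label $\ell(B)$ of a node is the label of the matched edge leaving it. Roots have label $0$.

Every outer node is \emph{scanned} or \emph{unscanned}, and roots start unscanned. A structure is \emph{active} if it has an unscanned node. Its unscanned nodes will always lie on one path from the root, and the deepest is its \emph{working node}. The \emph{size} of a structure is its number of atoms. A structure is \emph{on hold} while its size is at least $W^2$.

\begin{framed}
\noindent\textbf{Algorithm 3: a phase.} Repeat:
\begin{enumerate}
\item Run \textsc{Close}.
\item If at most $f/W^2$ structures are active and not on hold, end the phase.
\item Run \textsc{Extend}.
\end{enumerate}
\end{framed}

\subsubsection{Description of \textsc{Close}}

\emph{Informal description:} This operation eliminates tight pairs between outer nodes by augmenting or by contracting blossoms.

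\medskip\noindent
It applies to all structures, including those on hold. Repeat the next two steps until the second one changes nothing.
\begin{enumerate}
\item \textbf{Augment.} Number the structures. For each bit position and each $b\in\{0,1\}$ in turn, call \textsc{Match} on the following groups. Each active structure whose bit equals $b$ contributes its working node to $\cA$. Each structure whose bit differs from $b$ contributes the union of its outer nodes to $\cB$.

Every returned link completes an augmenting path between two roots. Augment $M$ along it. Then dissolve both structures, delete the blossoms created in them during this phase, and mark all their atoms as removed.

\item \textbf{Contract.} Probe from the vertices $v$ of all non-working outer nodes, if there are any, with offsets $-y(v)$. For each working node that has a tight pair to such a vertex, this finds one such pair and its route. By Step~1, the pair lies within one structure. Contract the cycle it closes in that tree into a new outer node, and mark this node unscanned.
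\end{enumerate}

\subsubsection{Description of \textsc{Extend}}

\emph{Informal description:} Many structures take one depth-first step. Each either lowers a label and takes over the subtree below it, or backtracks.

\medskip\noindent
Among the working nodes of structures not on hold, let $j$ be the most frequent label. \emph{Select} those with label $j$; they are the groups of $\cA$. Every matched edge between nodes with label greater than $j+1$ contributes one group to $\cB$, namely the union of its non-outer ends. Call \textsc{Match}.

Process the returned links one at a time. Suppose a link joins the selected node $B$ to the node $C$. Then $B$ \emph{overtakes} $C$: it makes $C$ its inner child through this link. If $C$ was inner, its whole subtree moves with it. If $C$ was unvisited, its mate becomes its child. In both cases, set the label of the matched edge at $C$ to $j+1$ and mark the mate of $C$ unscanned.

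Finally, mark as scanned every selected node that received no link.

\subsection{Changing the Dual (\textsc{Adjust})}

\emph{Informal description:} We cut the structures at a rare label and perform Edmonds' dual change on the scanned part above the cut.

\medskip\noindent
Choose $j\in\{1,\dots,W-1\}$ carried by the fewest inner nodes. At most $(f/2)/(W-1)\le f/W$ inner nodes have this label. Define
\begin{align*}
\cO&=\{\text{scanned outer nodes with label less than }j\},\\
\cI&=\{\text{inner nodes with label at most }j\}\cup\{\text{removed atoms}\}.
\end{align*}
For each $B\in\cO$, add $1$ to $y$ on $B$, and add $2$ to $z_B$ if $B$ is nontrivial. For each $B\in\cI$, subtract $1$ from $y$ on $B$, and subtract $2$ from $z_B$ if $B$ is nontrivial.

\section{Correctness}\label{sec:correct}

Fix an epoch whose residual graph satisfies Invariant~\ref{inv:scale}. We first analyze the structures, then the dual, and then the next residual graph. Since $G_0$ has nonnegative weights, Invariant~\ref{inv:scale} then follows for all epochs by induction.

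\begin{lemma}[Structure Invariants]\label{lem:struct}
Suppose that Invariant~\ref{inv:feas} holds at the start of a phase. Then the operations of the phase are well defined, and the following hold between operations.
\begin{enumerate}
\item[(S1)] Labels of outer nodes are at most $W-1$ and strictly increase along every path from a root.
\item[(S2)] The unscanned nodes of a structure lie on one path from its root.
\item[(S3)] If a tight pair joins a scanned outer node $B$ to a non-outer node $C$, then $\ell(C)\le\ell(B)+1$.
\item[(S4)] After \textsc{Close}, no tight pair joins two distinct outer nodes.
\end{enumerate}
Moreover, a subtree moved in a call of \textsc{Extend} has gained no nodes earlier in that call.
\end{lemma}
\begin{proof}
Properties (S1)--(S3) hold initially, and removing structures preserves them.

\emph{Properties (S1) and (S2).} A contraction gives the new node the label of the highest node on the cycle, so it preserves (S1). The cycle contains the working node. Hence all other surviving unscanned nodes are ancestors of the new node, which becomes the working node.

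Now consider \textsc{Extend}. A selected node and its ancestors have labels at most $j$, whereas an overtaken node has label greater than $j+1$. So a moved subtree never contains a selected node. It follows that no move creates a cycle and that no selected node moves. It also follows that nothing has been attached to a subtree before it moves, which is the last claim of the lemma.

Distinct links use distinct matched edges. Thus each target is still non-outer and has its old label when its turn comes. Its new label $j+1$ exceeds that of its parent and is below its old label. This proves (S1).

Just before $B$ overtakes $C$, every unscanned node in the structure of $B$ is $B$ or an ancestor of $B$. The unscanned nodes of the moved subtree lie on one downward path from the mate of $C$. So the receiving structure satisfies (S2). Losing a subtree cannot violate (S2).

\emph{Property (S3).} Suppose $B$ is marked scanned, and $C$ is a non-outer node with a tight pair to $B$. Either $\ell(C)\le j+1$ held before the call, or \textsc{Match} used the group of $C$ and now $\ell(C)=j+1$. So (S3) holds for $B$ at this moment. While $B$ stays scanned, its vertex set and label are fixed. Labels of non-outer nodes only decrease, and an outer node never becomes a non-outer node. Hence (S3) persists.

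\emph{Property (S4).} We claim that at the start of each iteration of \textsc{Close}, every tight pair between distinct outer nodes touches a working node. At the start of the phase, all outer nodes are working. The only vertices that become outer in \textsc{Extend} lie in mates of previously unvisited nodes, and these mates are working nodes when the call ends. The vertices that become outer in a contraction lie in the new working node. This proves the claim by induction.

Any two structure numbers differ in some bit. So after the augment step, no tight pair joins a working node to an outer node of another structure. If the contract step then changes nothing, no tight pair joins a working node to any other outer node. With the claim, this gives (S4).
\end{proof}

Define the \emph{value} of the dual as $D=y(U)-\sum_Bz_B\lfloor|B|/2\rfloor$.

\begin{lemma}[Effect of \textsc{Adjust}]\label{lem:adjust}
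Invariant~\ref{inv:feas} holds throughout the epoch. The $t$-th \textsc{Adjust} increases $D$ by at least $\phi_t-6f/W$. On the links that are matched edges or cycle edges, it increases no price and decreases prices by at most $4f/W$ in total.
\end{lemma}
\begin{proof}
Initially $p(u,v)=-2<-1\le d(u,v)$. Only \textsc{Adjust} changes prices. Blossoms created in a phase are outer, so every member of $\cI$ is an atom. A nontrivial atom has $z_B\ge2$, and hence $z$ stays nonnegative and even.

Prices inside a node or a removed atom do not change. Any other price rises by at most $2$, and it rises only if one end is in some $B\in\cO$ and the other end is not in a member of $\cI$. We claim that such a pair is not tight. Indeed, suppose a tight pair leaves $B$. Its other end is either removed or, by (S4), in a non-outer node $C$. In the second case, (S3) gives $\ell(C)\le j<W$. So $C$ is inner and belongs to $\cI$. This proves the claim. A pair that is not tight has $d(u,v)>p(u,v)+2$, so feasibility is preserved.

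At most $f/W^2$ structures are on hold. So at most $2f/W^2$ structures are active when the phase ends. By (S1) and (S2), there are at most $2f/W$ unscanned nodes.

Every non-root member of $\cO$ has its mate in $\cI$. Call a member of $\cI$ \emph{exceptional} if its mate is not in $\cO$. An exceptional member has label $j$, has an unscanned mate, or is removed. There are therefore at most $f/W+2f/W+f/W=4f/W$ exceptional members.

Cycle edges lie inside nodes or removed atoms, so their prices are unchanged. The price of a matched edge between two maximal blossoms falls by its number of exceptional ends. This proves the claim about links.

Finally, $D$ changes by $|\cO|-|\cI|$. This equals the number of scanned roots minus the number of exceptional members, which is at least $\phi_t-2f/W-4f/W$.
\end{proof}

\begin{lemma}[Outcome of an Epoch]\label{lem:epoch}
Let $M$, $(y,z,\Omega)$ and $\tau$ be returned by \textsc{Epoch}.
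\begin{enumerate}
\item[(a)] For every $u\in U$, we have $y(u)\le\tau-1$ and $\sum_{B\ni u}z_B\le2\tau$.
\item[(b)] Every $M'\subseteq M$ satisfies $\rho(M')\le p(M')+13f$.
\item[(c)] Every set $N$ of disjoint pairs from $U$ satisfies
\[
2\tau\,|U\setminus V(M)|\le\frac4K\Big(d(N)+W\,|U\setminus V(N)|+7f\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because \textsc{Adjust} has been executed $\tau$ times.

For (b), each link $e$ had $\rho(e)\le p(e)+18$ when it was found. A link survives its phase, and each later phase, only as a matched edge or a cycle edge. By Lemma~\ref{lem:adjust}, the prices of such links fall by at most $4f$ in total during the epoch. The bound follows from $|M'|\le f/2$.

For (c), use the dual after all $W$ adjustments. Its value is $D\ge\sum_{t=1}^W\phi_t-7f$, and it has $y\le W$. Feasibility and~\eqref{eq:price} give
\[
d(N)\ge p(N)\ge D-W\,|U\setminus V(N)| .
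\]
The sequence $\phi_t$ is nonincreasing. So each of the $K$ candidates $\tau'$ satisfies $\tau'\phi_{\tau'}/2\le\sum_{\tau'/2<t\le\tau'}\phi_t$. These ranges of $t$ are disjoint, and hence $\tau\phi_\tau\le(2/K)\sum_t\phi_t$. Combining the three inequalities proves (c).
\end{proof}

\begin{lemma}[The Next Residual Graph]\label{lem:next}
In $G_{i+1}$, every cycle has nonnegative weight and every path has weight at least $-2\tau$, in units of $\theta_i$.
\end{lemma}
\begin{proof}
Let $Q$ be a path or a cycle, and let $M'$ be its set of new refund edges. We may assume $M'\ne\emptyset$. Each subpath of $Q$ between consecutive edges of $M'$ lies in $G_i$ and joins two distinct vertices of $U$. Let $N$ be the set of these pairs of ends.

Then $(M\setminus M')\cup N$ is a matching. Since $M$ is full on every blossom, $|N[B]|\le|M'[B]|$ for all $B\in\Omega$. By feasibility and~\eqref{eq:price},
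\[
d(N)-p(M')\ \ge\ p(N)-p(M')\ \ge\ y(V(N))-y(V(M')).
\]
If $Q$ is a cycle, then $V(N)=V(M')$, so $\sigma(Q)\ge0$. If $Q$ is a path, then $V(M')$ has two additional vertices, each with $y\le\tau-1$. The two end segments of $Q$ each have weight at least $-1$. Hence $\sigma(Q)\ge-2(\tau-1)-2=-2\tau$.
\end{proof}

\section{Analysis of Approximation and Time Complexity}\label{sec:analysis}

We return to the original units. Let $\eta_i=\theta_i|U_i|$ be the error parameter of epoch $i$. The theorem follows from three bounds, which we prove in the subsections below.

\begin{lemma}[Upper Bound on the Time of an Epoch]\label{lem:time}
An epoch takes expected time $O(W^{17}m\log^{10}n)$.
\end{lemma}

\begin{lemma}[Upper Bound on the Number of Epochs]\label{lem:number}
The algorithm runs $q=O(\log n)$ epochs.
\end{lemma}

\begin{lemma}[Upper Bound on Prices and Errors]\label{lem:error}
We have $\sum_ip(M_i)\le\OPT$ and $\sum_i\eta_i\le2\eta_0+16\,\OPT/K$.
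\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lift}, $\partial X_i=U_i$ for all $i$. So $X_0$ is a $T$-join of $G$. We have $\eta_0\le\eps\,\OPT/200$, and therefore
\[
w(X_0)\le\sum_ip(M_i)+45\sum_i\eta_i\le\OPT+90\eta_0+\frac{720}{K}\OPT\le(1+\eps)\OPT .
\]
The running time follows from Lemmas~\ref{lem:time} and~\ref{lem:number}, since $W=2^{O(1/\eps)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first item, apply the theorem to the complete graph with $T=V$. Decompose the join into paths and cycles, and match the two ends of each path.

For the second, let $T$ be the odd-degree vertices of a minimum spanning tree. The tree weighs at most an optimal tour, and a minimum $T$-join weighs at most half of an optimal tour~\cite{Chr76,Ser78}. Take an Euler tour of the tree plus our join, and list the vertices in order of first appearance.

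For the third, let $T$ be the odd-degree vertices of $G$ and duplicate the edges of our join~\cite{EJ73}.
\end{proof}

\subsection{Time of an Epoch: Proof of Lemma~\ref{lem:time}}

Consider one phase. Every overtake lowers a label, so there are at most $fW/2$ overtakes. There are at most $f/2$ contractions. Unscanned nodes arise only as initial roots, from overtakes and from contractions. So nodes are marked scanned at most $3f/2+fW/2$ times. In total, there are at most $2fW$ overtakes and markings.

Each call of \textsc{Extend} selects more than $f/W^3$ nodes, and each selected node overtakes or is marked. Hence a phase makes at most $2W^4$ calls of \textsc{Extend}.

Only structures of size less than $W^2$ grow. In one call, such a structure gains either two atoms or one subtree. By Lemma~\ref{lem:struct}, this subtree was part of a single structure at the start of the call. So the maximum of $2$ and the largest size grows by at most $W^2$ per call. All sizes are therefore at most $2+2W^6\le3W^6$.

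If a structure does not contract in some iteration of \textsc{Close}, it does not contract later in the same call, since it is unchanged unless removed. So \textsc{Close} has $O(W^6)$ iterations. Each makes $O(\log n)$ calls of \textsc{Match} and one probe. The remaining work is $O(f\log n)$ per step. Thus a phase takes expected time $O(W^{10}m\log^{10}n)$.

An augmentation removes at most $6W^6$ atoms. So a phase not followed by \textsc{Adjust} performs more than $f/(6W^7)$ augmentations. An epoch has at most $f/2$ augmentations, and hence at most $W+3W^7$ phases. \qed

\subsection{Number of Epochs: Proof of Lemma~\ref{lem:number}}

Each epoch multiplies the scale by at least $2^K$. After $O(\log n)$ epochs we have $\theta_i\ge3n^2L$. From then on, all distances are at most $\theta_i$ because the weights were capped. The set $U_i$ has even size, so we may apply Lemma~\ref{lem:epoch}(c) to an arbitrary perfect pairing $N$. This gives
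\[
\eta_{i+1}\le\frac4K\Big(\frac12+7\Big)\eta_i\le\eta_i .
\]
Thus $|U_{i+1}|\le|U_i|/2$, and $O(\log n)$ further epochs suffice. \qed

\subsection{Prices and Errors: Proof of Lemma~\ref{lem:error}}

The refund edges of $G_q$ form a perfect matching of $T$. Together with an optimal $T$-join, they form an edge set in which all degrees are even. This set decomposes into cycles, so its weight $\OPT-\sum_ip(M_i)$ is nonnegative. This is the first claim.

Let $\nu_i=p(M_i)+45\eta_i$. For $i\ge q$, put $U_i=\emptyset$ and $\eta_i=\nu_i=0$. Fix $i<q$. Starting from the empty set, apply Lemma~\ref{lem:lift} to epoch $i+1$, if it exists, and then to epoch $i$. We get an edge set of $G_i$ of weight at most $\nu_i+\nu_{i+1}$ whose odd-degree vertices are $U_i\setminus U_{i+2}$. By Observation~\ref{obs:basic}(ii), there is a pairing $N$ of $U_i\setminus U_{i+2}$ with $d(N)\le\nu_i+\nu_{i+1}$ in $G_i$.

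Two epochs multiply the scale by at least $4^K=W$, so $W\theta_i|U_{i+2}|\le\eta_{i+2}$. Lemma~\ref{lem:epoch}(c) now gives
\begin{equation}\label{eq:rec}
\eta_{i+1}\le\frac4K\big(\nu_i+\nu_{i+1}+\eta_{i+2}+7\eta_i\big).
\end{equation}
We have $\nu_0\ge0$, because by Lemma~\ref{lem:lift} it bounds the weight of an edge set of $G$. Write $\eta=\sum_i\eta_i$, so that $\sum_i\nu_i\le\OPT+45\eta$. Summing~\eqref{eq:rec} over $i$ yields
\[
\eta-\eta_0\le\frac4K\big(2\,\OPT+98\eta\big).
\]
Since $392/K\le1/2$, the second claim follows. \qed

\section{Access to the Residual Graph}\label{sec:access}

We now prove Lemmas~\ref{lem:probe} and~\ref{lem:match}. Consider a graph with edge costs $c$ and a matching. A dual in the sense of Definition~\ref{def:dual} is a \emph{certificate} if every edge costs at least its price, with equality on matched edges and cycle edges. We write $\pi$ for the vertex values of a certificate, to distinguish them from $y$. The \emph{alternating cost} of a path is the cost of its unmatched edges minus the cost of its matched edges.

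We use a single search of the weighted blossom algorithm as a black box.

\begin{theorem}[Edmonds' Search \cite{Edm65,GMG86}; see also \cite{Gab18}]\label{thm:search}
Suppose we are given a graph with $n'$ vertices and $m'$ edges, a matching with a certificate, and $\delta\in[0,\infty]$. In $O((m'+n')\log n')$ time, one can update the certificate, raising $\pi$ at all free vertices by a common amount of at most $\delta$, until one of the following occurs.
\begin{enumerate}
\item[(a)] The amount reaches $\delta<\infty$.
\item[(b)] An augmenting path is found whose ends $a,b$ satisfy: its alternating cost is $\pi(a)+\pi(b)$.
\item[(c)] We have $\delta=\infty$ and the search is stuck. It has built an alternating forest of maximal blossoms, rooted at the free ones. All inner blossoms are single vertices, and every edge leaving an outer blossom ends at an inner vertex.
\end{enumerate}
\end{theorem}

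\subsection{Graph Representation}

We represent $G_i$ by a graph $H_i$ with $O(m)$ edges and a perfect matching.
\begin{itemize}
\item Each $x\in V$ gives two \emph{twins} $x^+,x^-$, joined by a matched edge of cost $0$.
\item Each edge $xx'\in E$ gives all four edges between the twins of $x$ and those of $x'$. They have cost $w(xx')$.
\item Each refund edge $uv$ gives two vertices $\hat u,\hat v$, joined by a matched edge of cost $p(uv)$. The vertex $\hat u$ is joined to $u^+$ and $u^-$ at cost $0$, and likewise for $\hat v$.
\end{itemize}
Consider an alternating path that starts and ends with an edge between twins. It projects to a path in $G_i$ whose weight equals the alternating cost. Conversely, every path in $G_i$ arises in this way, with any prescribed twin as the last vertex.

We maintain a certificate for the perfect matching of $H_i$. For $H_0$ we take $\pi\equiv0$ and no nontrivial blossoms.

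\subsection{Maintaining the Certificate}

Let epoch $i$ return $M$ and $(y,z,\Omega)$, and work in units of $\theta_i$. Define the \emph{level} of a pair by $\lev(u,v)=\frac12\sum_{B\ni u,v}z_B$. By Lemma~\ref{lem:epoch}(a), this is an integer between $0$ and $W$. Let $M_{>t}$ consist of the edges of $M$ of level greater than $t$.

\begin{lemma}\label{lem:nocollision}
Let $t\ge0$ be an integer, and let $u,v\in U$ be distinct and not covered by $M_{>t}$. In $G_i$ with the refund edges of $M_{>t}$ added, every $u$--$v$ path $Q$ satisfies $\sigma(Q)>y(u)+y(v)-2t$.
\end{lemma}
\begin{proof}
Let $M'=Q\cap M_{>t}$. Deleting these edges splits $Q$ into paths of $G_i$. Their ends form a set $N$ of $|M'|+1$ disjoint pairs. Let $n_k$ and $m_k$ count the pairs of level at least $k$ in $N$ and $M'$, respectively. Strict feasibility gives
\[
\sigma(Q)>p(N)-p(M')=y(u)+y(v)-2\sum_{k\ge1}(n_k-m_k).
\]
For $k\le t$ we have $m_k=|M'|$, so $n_k-m_k\le1$.

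Now let $k>t$. By laminarity, there is a family of disjoint blossoms such that a pair has level at least $k$ exactly when it lies inside one of them. All edges of $M$ inside these blossoms belong to $M_{>t}$, so $M_{>t}$ is full on each of them. Since $(M_{>t}\setminus M')\cup N$ is a matching, we get $n_k\le m_k$.
\end{proof}

To pass from $H_i$ to $H_{i+1}$, add $\hat u$ and its two edges of cost $0$ for every $u\in V(M)$. These vertices are free. Set $\pi(\hat u)=y(u)-\Lambda$, where $\Lambda\ge W$ is large enough that we still have a certificate. Then, for $t=W,W-1,\dots,0$, do the following.
\begin{enumerate}
\item Use Theorem~\ref{thm:search} to raise every free $\hat u$ to $\pi(\hat u)=y(u)-t$.
\item For each $uv\in M$ of level $t$, add $\hat u\hat v$ as a matched edge of cost $p(u,v)$.
\end{enumerate}
Outcome (b) cannot occur in Step~1. An augmenting path between $\hat u$ and $\hat v$ would project to a path of weight $\pi(\hat u)+\pi(\hat v)\le y(u)+y(v)-2t$, contradicting Lemma~\ref{lem:nocollision}.

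In Step~2, the free vertices $\hat u$ and $\hat v$ are bases of different maximal blossoms, and $p(u,v)=\pi(\hat u)+\pi(\hat v)$. So we keep a certificate. At the end we have a certificate for $H_{i+1}$, and the total time is $O(Wm\log n)$.

\subsection{Implementation of \textsc{Probe}: Proof of Lemma~\ref{lem:probe}}

\paragraph{Distances.}
Work on a copy of $H_i$ and its certificate. Add a free vertex $r$, joined to both twins of each $s\in S$ at cost $a_s$. Choose $\pi(r)$ small enough to keep a certificate, and run Theorem~\ref{thm:search} with $\delta=\infty$. There is only one free vertex, so the outcome is (c).

Let $R$ be the maximal blossom containing $r$. Suppose that both twins of $x$ are adjacent to $R$. The twins are mates and the base of $R$ is free, so either both or neither lie in $R$. If neither does, then both are inner. This is impossible, because the mate of an inner vertex is outer. Since $G$ is connected, it follows that $R$ contains all twins.

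Flipping an even alternating path from $r$ to $x^+$ gives a matching that misses only $x^+$. By~\eqref{eq:price} applied to the certificate, the alternating cost of the path is at least $\pi(r)-\pi(x^+)$. The canonical path attains equality. Therefore
\[
\min_{s\in S}\big(a_s+d(s,x)\big)=\pi(r)-\pi(x^+),
\]
and we return the projection of the canonical path.

\paragraph{At most two sources.}
Let $\{r\}=R_0\subset R_1\subset\dots\subset R_k=R$ be the blossoms containing $r$. Read canonical paths starting from $r$. A path to a vertex of $R_j\setminus R_{j-1}$ first follows the canonical path to the end in $R_{j-1}$ of one of two cycle edges of $R_j$. It crosses this edge and then stays in $R_j\setminus R_{j-1}$.

By induction, every canonical path that meets $R_j\setminus R_{j-1}$ starts with one of these two prefixes. So these paths have at most two different first edges. Two twins lie in the same set $R_j\setminus R_{j-1}$, and the claim follows.

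\paragraph{Storing the paths.}
Store each path, along with its reverse, in a persistent balanced tree. Concatenation and access by position then take $O(\log n)$ time.

Process the blossoms from the bottom up, maintaining an auxiliary forest on the vertices. For a blossom $B$ with children $B_0,\dots,B_{2k}$, attach the base of each $B_j$ with $j\ge1$ to the base of $B$. Annotate this forest edge with the canonical path between the two bases. The canonical path from a vertex to the base of its largest processed blossom is then the concatenation of the annotations up to its root. With path compression, evaluating it costs $O(\log n)$ amortized concatenations~\cite{Tar79}.

To build the $2k$ annotations for $B$, first evaluate the paths from the ends of its cycle edges. Then sweep the cycle once in each direction, using $O(k)$ concatenations. The blossoms have $O(n)$ children in total. So all paths are built in $O(n\log^2n)$ time. \qed

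\subsection{Implementation of \textsc{Match}: Proof of Lemma~\ref{lem:match}}

Think of $u\in U$ as the center of a ball of radius $y(u)$. Feasibility says that balls of different atoms barely overlap, and a tight pair is a pair of balls that nearly touch. We first find $O(m)$ places where they can touch. We then match those places.

\subsubsection{Portals}

Call a vertex $x$ \emph{deep} for $u\in U$ if $y(u)-d(u,x)\ge1$. If $x$ is deep for $u$ and $u'$, then Observation~\ref{obs:basic}(i) gives $d(u,u')\le y(u)+y(u')$. By Invariant~\ref{inv:feas},
\begin{equation}\label{eq:deep}
\text{all terminals of $U$ for which $x$ is deep lie in one atom.}
\end{equation}

Let $A$ and $B$ be the unions of the groups in $\cA$ and $\cB$. We may assume both are nonempty. One probe computes, for every vertex $x$, the value
\[
h_A(x)=\max_{u\in A}\big(y(u)-d(u,x)\big)
\]
and a maximizer $o_A(x)$. An \emph{$A$-claim} is a triple (owner, location, value) of one of two kinds:
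\begin{itemize}
\item $(u,u,y(u))$, for $u\in A$;
\item $(o_A(x),x',h_A(x)-\sigma(e))$, for an edge $e=xx'$ of $G_i$ taken in either direction.
\end{itemize}
A claim $(u,x,g)$ comes with a $u$--$x$ walk of at most two pieces and of weight $y(u)-g$. Define $h_B$, $o_B$ and $B$-claims symmetrically. There are $O(m)$ claims.

For every $A$-claim $(u,x,g)$ with $g+h_B(x)\ge-2$, record a \emph{direct link} from $u$ to $o_B(x)$ through $x$. Its route has at most three pieces and weight at most $y(u)+y(o_B(x))+2$. Record direct links for $B$-claims in the same way.

A claim of value greater than $-3$ is a \emph{portal}. An $A$-portal and a $B$-portal are \emph{close} if their locations have distance at most $4$.

\begin{lemma}\label{lem:portal}
Let $u\in A$ and $v\in B$ form a tight pair. Then their atoms are joined by a direct link, or their atoms contain the owners of two close portals.
\end{lemma}
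\begin{proof}
Let $P=(x_0,\dots,x_k)$ be a shortest path from $u$ to $v$. Put
\[
\alpha_l=y(u)-\sigma(P[x_0,x_l]),\qquad \beta_l=y(v)-\sigma(P[x_l,x_k]).
\]
Then $\alpha_l+\beta_l\ge-2$, $h_A(x_l)\ge\alpha_l$ and $h_B(x_l)\ge\beta_l$. By~\eqref{eq:deep}, if $\alpha_l\ge1$ then $o_A(x_l)$ lies in the atom of $u$. The symmetric statement holds for $\beta_l$.

If $\alpha_k\ge1$, then the claim $(v,v,y(v))$ gives the desired direct link. Otherwise, let $a$ be the first index with $\alpha_a<1$. There is an $A$-claim at $x_a$ of value at least $\alpha_a$ whose owner is in the atom of $u$. It is of the first kind if $a=0$, and it comes from the edge $x_{a-1}x_a$ otherwise. If $\beta_a\ge1$, this claim gives the desired direct link.

Otherwise, let $b\ge a$ be the last index with $\beta_b<1$. Symmetrically, there is a $B$-claim at $x_b$ of value at least $\beta_b$ whose owner is in the atom of $v$. If $\alpha_b\ge1$, it gives the desired direct link.

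In the remaining case, $\alpha_a,\beta_a,\alpha_b,\beta_b$ are all less than $1$, and hence all greater than $-3$. So both claims are portals. They are close because $d(x_a,x_b)\le\alpha_a-\alpha_b<4$.
\end{proof}

\subsubsection{Algorithm}

First choose direct links greedily, using each group at most once. Call a portal \emph{live} if the group of its owner is unused. Let $\Gamma$ be the bipartite graph of close pairs of live portals. We never construct $\Gamma$. Given a set of portals on one side, a probe from their locations with zero offsets finds a neighbor in that set for each portal of the other side that has one. In particular, one probe tests whether $\Gamma$ has an edge.

Let $\lambda=O(\log n)$ be such that the number of portals is at most $2^{\lambda-1}$. While $\Gamma$ has an edge, perform a \emph{round}. Fix $\Gamma$ as it is at the start of the round. For each pair $s,t\in\{1,2,4,\dots,2^{\lambda-1}\}$, do the following.
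\begin{enumerate}
\item Independently sample each $A$-portal of $\Gamma$ with probability $1/(16t)$ and each $B$-portal with probability $1/(16s)$.
\item Using two probes, assign every portal that has a sampled neighbor to one such neighbor. Let $\mathrm{St}(c)$ be the set of portals assigned to $c$.
\item Consider each sampled $A$-portal $a'$ that was assigned to some $b'$. While there are live portals $a\in\mathrm{St}(b')$ and $b\in\mathrm{St}(a')$, output a link between their owners and mark their groups as used.
\end{enumerate}
The route in Step~3 visits the locations of $a,b',a',b$ in this order. It has at most $2+3+2=7$ pieces. If the owners are $u$ and $v$, its weight is at most $(y(u)+3)+3\cdot4+(y(v)+3)$. So the link is admissible. Step~3 takes $O(m)$ time if each portal is deleted from its set when it is found not to be live.

At termination, no direct link and no close pair of portals joins two unused groups. By Lemma~\ref{lem:portal}, neither does a tight pair.

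\subsubsection{Running Time}

Suppose $\Gamma$ has $\mu>0$ edges at the start of a round. We show that the round deletes $\Omega(\mu/\lambda^4)$ of them in expectation.

For some $s$ and $t$, at least $\mu/\lambda^2$ edges join an $A$-portal of degree in $(s/2,s]$ to a $B$-portal of degree in $(t/2,t]$. There are at most $2\mu/s$ and $2\mu/t$ such portals, respectively. In the subgraph formed by these edges, repeatedly delete $A$-portals of degree below $s/(8\lambda^2)$ and $B$-portals of degree below $t/(8\lambda^2)$. This deletes at most $\mu/(2\lambda^2)$ edges. So the remaining graph $\Gamma'$ has at least $\mu/(2\lambda^2)$ edges.

Consider the sample for this pair $(s,t)$. Call an edge $a'b'$ of $\Gamma'$ \emph{good} if both ends are sampled and each end $c$ satisfies two conditions:
\begin{itemize}
\item the other end is the only sampled $\Gamma$-neighbor of $c$;
\item at least half of the $\Gamma'$-neighbors of $c$ have $c$ as their only sampled $\Gamma$-neighbor.
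\end{itemize}
Condition on both ends being sampled. For each end, the first condition fails with probability at most $1/16$, by a union bound. The second fails with probability at most $1/8$, by the same bound and Markov's inequality. So an edge of $\Gamma'$ is good with probability at least $1/(512st)$.

Good edges are vertex-disjoint, so the sets $\mathrm{St}(\cdot)$ of their ends are disjoint. For a good edge $a'b'$, the portal $a'$ is assigned to $b'$. Hence, after the round, one of $\mathrm{St}(a')$ and $\mathrm{St}(b')$ has no live portal. Each of these two sets has total $\Gamma$-degree at least $st/(32\lambda^2)$. An edge of $\Gamma$ is counted at most twice in these degree sums. The expected number of deleted edges is therefore at least
\[
\frac12\cdot\frac{\mu}{2\lambda^2}\cdot\frac1{512st}\cdot\frac{st}{32\lambda^2}=\Omega(\mu/\lambda^4).
\]
Initially $\mu=O(m^2)$, so the expected number of rounds is $O(\log^5n)$. Each round makes $O(\log^2n)$ probes. The expected time is $O(m\log^9n)$. \qed

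\section{Proof of Lemma~\ref{lem:lift}}\label{sec:lift}

We work in $G_i$ with $\theta_i=1$, and write $M=M_i$ and $f=|U_i|$. We first show how to merge overlapping paths. The \emph{end graph} of a list of paths has one edge for each path, joining the two ends of that path.

\begin{lemma}[Merging Paths]\label{lem:merge}
Let $P_1,\dots,P_k$ be paths of $G_i$. Let $Z$ be a set of their ends that has an even number of vertices in each component of the end graph. Then there is an edge set $Y$ with $\partial Y=Z$ and
\[
\sigma(Y)\le\sum_j\sigma(P_j)+4k .
\]
It can be found in $O(\log n)$ time per vertex occurrence on the paths.
\end{lemma}
\begin{proof}
We insert the paths one at a time into an initially empty forest $F$. Walk along the current path $P$. Whenever the walk is at a vertex of a previously built tree, skip to the last vertex of $P$ in that tree. Add all other edges and vertices of $P$ to $F$.

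Suppose the walk meets $c$ trees. It skips at most $c$ subpaths and keeps at most $c+1$. The kept subpaths and these trees form one tree, which contains both ends of $P$. So the number of trees changes by $1-c$. Summing over the paths shows that the values $c$ add up to at most $k$. Thus at most $k$ subpaths are skipped and at most $2k$ are kept. Each skipped subpath has weight at least $-1$, so
\[
\sigma(F)\le\sum_j\sigma(P_j)+k\qquad\text{and}\qquad|\partial F|\le4k .
\]

Each tree of $F$ contains an even number of vertices of $Z$. Hence there is $Y\subseteq F$ with $\partial Y=Z$. The forest $F\setminus Y$ has at most $|\partial F|+|Z|\le6k$ vertices of odd degree. It therefore decomposes into at most $3k$ paths, which gives $\sigma(Y)\le\sigma(F)+3k$.

A union-find structure identifies the trees met by each path, and $Y$ is found by one traversal of $F$.
\end{proof}

\paragraph{Collecting the paths.}
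Let $M'=X\cap M$. The set $X\setminus M'$ lies in $G_i$ and has weight $\sigma(X)+p(M')$. Its odd-degree vertices are $\partial X\cup V(M')$. Pair them up by paths, using Observation~\ref{obs:basic}(ii). Add all pieces of the routes of $M\setminus M'$ to this list.

By Lemma~\ref{lem:epoch}(b), the list has total weight at most $\sigma(X)+p(M)+13f$. The set $Z=\partial X\cup V(M)$ is partitioned into at most $f/2$ pairs, each connected in the end graph. Each pair accounts for at most seven paths.

\paragraph{Shortening the paths.}
The routes may be too long to read in full. For each probe and each of its sources $s$, process the listed pieces from $s$ one at a time. Read a piece from its far end. Stop at the first vertex that is $s$ or was already read for this probe and source, and discard the rest. If the stopping vertex is interior to an earlier retained path of this probe and source, split that path there.

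By induction, the far end of every such piece is still connected to $s$ in the end graph. There are at most $7f/2$ pieces, so discarding their remainders increases the total weight by at most $7f/2$. Each piece causes at most one split, so at most $7f$ paths result.

By Lemma~\ref{lem:probe}, a vertex lies on paths from at most two sources of one probe. So for each probe we read at most $2n$ vertices, plus one stopping vertex per piece. Reading and merging these paths takes no more time, up to a constant factor, than the probes themselves. The paths from $X$ and the single-edge pieces add $O(m\log n)$ time.

\paragraph{Merging.}
Apply Lemma~\ref{lem:merge} to the resulting paths and $Z$. We obtain $X'$ with $\partial X'=Z$ and
\[
\sigma(X')\le\sigma(X)+p(M)+13f+\tfrac72f+28f\le\sigma(X)+p(M)+45f .
\]
This proves Lemma~\ref{lem:lift}. \qed

\begin{thebibliography}{MMSS25}
\small

\bibitem[ASZ20]{ASZ20} A.~Andoni, C.~Stein, and P.~Zhong. Parallel approximate undirected shortest paths via low hop emulators. In \emph{STOC}, 2020.

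\bibitem[Che26]{Che26} J.~Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: A unified framework. arXiv:2611.02105, 2026.

\bibitem[CHLP01]{CHLP01} R.~Cole, R.~Hariharan, M.~Lewenstein, and E.~Porat. A faster implementation of the Goemans--Williamson clustering algorithm. In \emph{SODA}, 2001.

\bibitem[Chr76]{Chr76} N.~Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical report, Carnegie Mellon University, 1976.

\bibitem[CQ18]{CQ18} C.~Chekuri and K.~Quanrud. Fast approximations for Metric-TSP via linear programming. arXiv:1802.01242, 2018.

\bibitem[DP14]{DP14} R.~Duan and S.~Pettie. Linear-time approximation for maximum weight matching. \emph{J. ACM}, 61(1), 2014.

\bibitem[DPS18]{DPS18} R.~Duan, S.~Pettie, and H.-H.~Su. Scaling algorithms for weighted matching in general graphs. \emph{ACM Trans. Algorithms}, 14(1), 2018.

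\bibitem[Edm65]{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards B}, 69, 1965.

\bibitem[EJ73]{EJ73} J.~Edmonds and E.~L.~Johnson. Matching, Euler tours and the Chinese postman. \emph{Math. Program.}, 5, 1973.

\bibitem[FMU22]{FMU22} M.~Fischer, S.~Mitrovi\'c, and J.~Uitto. Deterministic $(1+\eps)$-approximate maximum matching with $\poly(1/\eps)$ passes in the semi-streaming model and beyond. In \emph{STOC}, 2022. arXiv:2106.04179.

\bibitem[Gab18]{Gab18} H.~N.~Gabow. Data structures for weighted matching and extensions to $b$-matching and $f$-factors. \emph{ACM Trans. Algorithms}, 14(3), 2018.

\bibitem[GMG86]{GMG86} Z.~Galil, S.~Micali, and H.~N.~Gabow. An $O(EV\log V)$ algorithm for finding a maximal weighted matching in general graphs. \emph{SIAM J. Comput.}, 15(1), 1986.

\bibitem[GP02]{GP02} H.~N.~Gabow and S.~Pettie. The dynamic vertex minimum problem and its application to clustering-type approximation algorithms. In \emph{SWAT}, 2002.

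\bibitem[GS21]{GS21} H.~N.~Gabow and P.~Sankowski. Algorithms for weighted matching generalizations II: $f$-factors and the special case of shortest paths. \emph{SIAM J. Comput.}, 50(2), 2021.

\bibitem[GT91]{GT91} H.~N.~Gabow and R.~E.~Tarjan. Faster scaling algorithms for general graph-matching problems. \emph{J. ACM}, 38(4), 1991.

\bibitem[Gua62]{Gua62} M.~Guan. Graphic programming using odd or even points. \emph{Chinese Mathematics}, 1, 1962.

\bibitem[GW95]{GW95} M.~X.~Goemans and D.~P.~Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 24(2), 1995.

\bibitem[HM85]{HM85} D.~S.~Hochbaum and W.~Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM}, 32(1), 1985.

\bibitem[HS23]{HS23} S.-E.~Huang and H.-H.~Su. $(1-\eps)$-approximate maximum weighted matching in $\poly(1/\eps,\log n)$ time in the distributed and parallel settings. In \emph{PODC}, 2023.

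\bibitem[Li20]{Li20} J.~Li. Faster parallel algorithm for approximate shortest path. In \emph{STOC}, 2020.

\bibitem[Meh88]{Meh88} K.~Mehlhorn. A faster approximation algorithm for the Steiner problem in graphs. \emph{Inform. Process. Lett.}, 27(3), 1988.

\bibitem[MMSS25]{MMSS25} S.~Mitrovi\'c, A.~Mukherjee, P.~Sankowski, and W.-H.~Sheu. Faster semi-streaming matchings via alternating trees. In \emph{ICALP}, 2025.

\bibitem[MS25]{MS25} S.~Mitrovi\'c and W.-H.~Sheu. A framework for boosting matching approximation: Parallel, distributed, and dynamic. In \emph{SPAA}, 2025.

\bibitem[OAI26]{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Seb90]{Seb90} A.~Seb\H{o}. Undirected distances and the postman-structure of graphs. \emph{J. Combin. Theory Ser. B}, 49(1), 1990.

\bibitem[Ser78]{Ser78} A.~I.~Serdyukov. On some extremal walks in graphs (in Russian). \emph{Upravlyaemye Sistemy}, 17, 1978.

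\bibitem[She17]{She17} J.~Sherman. Generalized preconditioning and undirected minimum-cost flow. In \emph{SODA}, 2017.

\bibitem[Tar79]{Tar79} R.~E.~Tarjan. Applications of path compression on balanced trees. \emph{J. ACM}, 26(4), 1979.

\bibitem[VA99]{VA99} K.~R.~Varadarajan and P.~K.~Agarwal. Approximation algorithms for bipartite and non-bipartite matching in the plane. In \emph{SODA}, 1999.

\end{thebibliography}
\end{document}
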